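\documentclass[10pt]{amsart}
\usepackage{latexsym, amsmath, amssymb, amsthm}
\usepackage[T1]{fontenc}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\M}{\mathcal M}
\newcommand{\R}{{\mathbb R}}
\newcommand{\tv}{{\tilde{v}}}
\newcommand{\tphi}{{\tilde{\phi}}}
\newcommand{\BK}{\Box_{\mathbf K}}
\newcommand{\U}{\mathcal U}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\WF}{\operatorname{WF}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Sharp Strichartz estimates on subextremal Kerr backgrounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove global in time Strichartz estimates for the wave equation on every Kerr space-time with $|a|<M$, for the same exponents as in Minkowski space and with no loss of derivatives. Earlier results required $|a|\ll M$, and excluded the sharp exponents even in the Schwarzschild case. We also show that the sharp estimates fail when $|a|=M$. As an application, we solve the energy critical semilinear wave equation globally for small data.
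\end{abstract}

\maketitle

\section{Introduction}

Strichartz estimates measure the dispersion of linear waves in a form that applies directly to nonlinear problems with finite energy data. They were obtained on the Schwarzschild background by Marzuola, Metcalfe, Tataru and Tohaneanu \cite{MMTT}, and on Kerr backgrounds with $|a|\ll M$ by Tohaneanu \cite{To}. Both results leave out the sharp exponents. In this paper we prove the estimates for all exponents and all $|a|<M$, and we show that this condition on $a$ cannot be relaxed.

In Boyer-Lindquist coordinates $(t,r,\phi,\theta)$ the inverse Kerr metric is given by
\[
\varrho^2 g^{-1}=\Delta\,\partial_r^2-\frac{\big((r^2+a^2)\partial_t+a\partial_\phi\big)^2}{\Delta}+\partial_\theta^2+\Big(a\sin\theta\,\partial_t+\frac{\partial_\phi}{\sin\theta}\Big)^2,
\]
where $\Delta=r^2-2Mr+a^2$ and $\varrho^2=r^2+a^2\cos^2\theta$. We write $\BK$ for its d'Alembertian. The roots of $\Delta$ are $r_\pm=M\pm\sqrt{M^2-a^2}$, and $r=r_+$ is the event horizon. If $|a|<M$, the radii of the trapped null geodesics fill a compact interval $J_0\subset(r_+,\infty)$.

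The metric extends smoothly across the horizon in the coordinates $(v_+,r,\phi_+,\theta)$, where
\[
dv_+=dt+(r^2+a^2)\Delta^{-1}dr,\qquad d\phi_+=d\phi+a\Delta^{-1}dr .
\]
As in \cite{MMTT,To} we set $\tv=v_+-\mu(r)$ and $\tphi=\phi_+-\nu(r)$, where $\mu,\nu$ are any smooth functions such that:

(i) $\tv=t$ and $\tphi=\phi$ for $r\ge r_\flat$, for some $r_+<r_\flat<\min J_0$;

(ii) the surfaces $\tv=const$ are space-like.

\noindent Condition (ii) reads $\Delta\mu'^2-2(r^2+a^2)\mu'+a^2\sin^2\theta<0$. It is convex in $\mu'$ and holds for $\mu'=1$, so such functions exist. We regard $(r,\tphi,\theta)$ as polar coordinates for $x\in\R^3$, and put $\nabla=(\partial_\tv,\partial_x)$.

For $r_-<r_e<r_+$ we work in the region $\M_R=\{\tv\ge0,\ r\ge r_e\}$. Its boundary consists of the initial surface $\Sigma_R^-=\M_R\cap\{\tv=0\}$ and the space-like exit surface $\Sigma_R^+=\M_R\cap\{r=r_e\}$. The corresponding energies are
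\[
E[u](\tv)=\int_{r\ge r_e}|\nabla u(\tv)|^2dx,\qquad E[u](\Sigma_R^-)=E[u](0),\qquad E[u](\Sigma_R^+)=\int_{\Sigma_R^+}|\nabla u|^2r_e^2\,d\tv\,d\omega .
\]
The energy space is the completion of the smooth data with bounded support.

We call $(\rho,p,q)$ a Strichartz pair if
\begin{equation}\label{pairs}
\frac1p+\frac3q=\frac32-\rho,\qquad \frac1p+\frac1q\le\frac12,\qquad 2<p\le\infty,\qquad (p,q)\neq(\infty,\infty).
\end{equation}
The pair is sharp if $1/p+1/q=1/2$, in which case $\rho=2/p$. These are the exponents of the Strichartz estimates in $\R\times\R^3$, see \cite{Str,GV,KT}; the case $p=q=\infty$ fails there because $\dot H^{3/2}\not\subset L^\infty$. The estimates for sharp pairs imply the others. For smooth variable coefficients they hold locally in time \cite{MSS}. They hold globally for small asymptotically flat perturbations of the Minkowski metric, by the work of Metcalfe and Tataru \cite{MT}.

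On Kerr backgrounds the starting point is local energy decay. The estimate for $|a|\ll M$ used in \cite{To} is due to Tataru and Tohaneanu \cite{TT}. The range $|a|<M$ was settled by Dafermos, Rodnianski and Shlapentokh-Rothman \cite{DRSR}. These estimates necessarily degenerate at the trapped set, since a wave of frequency $1/h$ can stay near it for a time of order $|\ln h|$. Adding up local Strichartz estimates therefore costs a power of $|\ln h|$. In \cite{MMTT,To} this loss is absorbed by a Sobolev embedding, which is not available for sharp pairs.

Our main result is the following. Here $\dot H^{s,q}=|D_x|^{-s}L^q(\R^3)$, and norms in $\M_R$ are restriction norms.

\begin{theorem}\label{thm1}
Let $|a|<M$, and let $u$ solve $\BK u=f$ in $\M_R$. Then for any two Strichartz pairs $(\rho_1,p_1,q_1)$ and $(\rho_2,p_2,q_2)$, sharp or not,
\begin{equation}\label{mainest}
E[u](\Sigma_R^+)+\sup_{\tv}E[u](\tv)+\|\nabla u\|^2_{L^{p_1}\dot H^{-\rho_1,q_1}}\lesssim E[u](\Sigma_R^-)+\|f\|^2_{L^{p_2'}\dot H^{\rho_2,q_2'}} .
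\end{equation}
\end{theorem}

To our knowledge the sharp estimates are new even for $a=0$, and the nonsharp ones are new when $a$ is not small. In the extremal case the sharp estimates are false, even for the homogeneous equation in the exterior region.

\begin{theorem}\label{thm2}
Let $|a|=M$, take $r_e=M$ and any $r_\flat>M$, and let $(\rho,p,q)$ be a sharp pair with $p<\infty$. Then there is no constant $C$ such that
\[
\|\nabla u\|^2_{L^p\dot H^{-\rho,q}}\le C\,E[u](\Sigma_R^-)
\]
for all smooth solutions of $\BK u=0$ in $\M_R$ whose data have bounded support.
\end{theorem}

Theorem~\ref{thm1} also gives the small data theory for the energy critical equation, which was obtained in \cite{MMTT,To} for $|a|\ll M$.

\begin{theorem}\label{thm3}
Let $|a|<M$. If $E[u](\Sigma_R^-)$ is small enough, then $\BK u=\pm u^5$ has a unique finite energy solution $u\in L^5L^{10}(\M_R)$. The left side of \eqref{mainest} is $\lesssim E[u](\Sigma_R^-)$, and in these norms $u$ is a Lipschitz function of the data.
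\end{theorem}

For the Schr\"odinger equation with hyperbolic trapping, Burq, Guillarmou and Hassell \cite{BGH} removed a similar logarithmic loss using dispersive estimates on logarithmic time intervals; see also \cite{HSTZ}. In Kerr the trapping is only normally hyperbolic \cite{WZ,Dy1}, and the trapped geodesics have conjugate points. We use two other facts instead. First, a wave which nearly saturates the local $L^4$ Strichartz estimate must at some time concentrate its energy in a ball of radius $h^{1/2}$. Second, near the trapped set the fraction of energy that can pass from one such ball to another decays exponentially in time.

Refinements of the first kind are known for the flat wave equation \cite{Ra}. Our proof uses the level set form of the $TT^*$ argument, as in \cite{Bo}, and a Lorentz space bound of Bak and Seeger \cite{BS}. For the second fact we combine the graph transform of \cite{HPS} with Dyatlov's idea \cite{Dy2} of quantizing the defining function of the unstable manifold. The approximate solution behind Theorem~\ref{thm2} is modeled on the self-similar near horizon waves studied in \cite{CGZ,GZ,Ga}.

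\section{The Strichartz estimates}\label{sec2}

In this section we reduce Theorems~\ref{thm1} and \ref{thm3} to an estimate in a bounded region, Proposition~\ref{local}, which is proved in the next section. We assume $|a|<M$. By approximation we may take the data and $f$ to be real, smooth, and of bounded support.

Fix $r_-<r_0<r_e$, and a cutoff $\chi_0(r)$ which is supported in $r>r_0$ and equals $1$ for $r\ge r_e$. We extend the data to $r\ge r_0$ with comparable energy, and replace an extension of $f$ by its product with $\chi_0$. This does not change $u$ in $\M_R$. From now on $E[u](\tv)$ is the energy in $r\ge r_0$; by Hardy's inequality it controls the local $H^1$ norm. We will bound $\nabla(\chi_0u)$ in the Strichartz spaces on all of $\R^3$. For $q<\infty$, multiplication by $C_0^\infty$ functions is bounded on $\dot H^{\rho,q'}$ and $\dot H^{-\rho,q}$, because $0\le\rho<3/q'$. On bounded sets these norms are equivalent to the inhomogeneous ones.

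We first recall the results that we need, in addition to the local Strichartz estimates of \cite{MSS}. Let $\mathbb T[u]$ be the energy-momentum tensor. By the red shift \cite{DR}, there are $r_1\in(r_+,r_\flat)$, as close to $r_+$ as we wish, and a stationary future time-like vector field $Y$ with deformation tensor $\pi^Y$, such that
\begin{equation}\label{red}
\mathbb T[u]\cdot\pi^Y\gtrsim|\nabla u|^2\quad\text{for } r_0\le r\le r_1,\qquad Yr<0\quad\text{at }r=r_1 .
\end{equation}
To pass from a neighborhood of $r_+$ down to $r_0$, where $dr$ is time-like, one multiplies $Y$ by a function which decreases rapidly as $r$ decreases. Let $\chi(r)\geq 0$ equal $1$ for $r\le r_1$ and vanish for $r\ge r'$. The energy $E_\chi\approx\int\chi|\nabla u|^2dx$ associated to $\chi Y$ then satisfies
\begin{equation}\label{red2}
\frac{d}{d\tv}E_\chi+cE_\chi\lesssim\int_{r_1\le r\le r'}|\nabla u|^2dx+\int_{r\le r'}|\BK u|^2dx .
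\end{equation}
The same computation in $r\ge r_e$ also controls the flux through $\Sigma_R^+$.

\begin{theorem}[{\cite[Theorem 3.1]{DRSR}}]\label{LE}
There is a compact interval $J\subset(r_+,\infty)$, containing $J_0$ in its interior, with the following property. If $\BK u=0$ and $\Omega=\{r_0<r<R_0\}$, then
\[
E[u](\Sigma_R^+)+\sup_\tv E[u](\tv)+\|u\|^2_{L^2(\R^+\times\Omega)}+\|\nabla u\|^2_{L^2(\R^+\times(\Omega\setminus\{r\in J\}))}\lesssim_{R_0}E[u](0).
\]
\end{theorem}

In \cite{DRSR} this is stated for $r\ge r_+$. The interior terms follow from \eqref{red2} with $r'<\min J$ and the Poincar\'e inequality.

Near infinity we use a metric $\tilde g$ on $\R\times\R^3$ which equals the Minkowski metric for $r\le R/2$, equals the Kerr metric for $r\ge R$, and is interpolated by a cutoff in $r/R$. For large $R$ it is a small perturbation in the sense of \cite{MT}. We fix such an $R>\max J$.

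\begin{theorem}[{\cite[Theorem 6]{MT}, \cite[Proposition 2.2]{MT2}}]\label{far}
Let $\Box_{\tilde g}w=f+F$, with $F$ supported in $r\le 4R$. For Strichartz pairs with $q_1,q_2<\infty$ we have
\[
\|\nabla w\|_{L^{p_1}\dot H^{-\rho_1,q_1}}\lesssim\|\nabla w(0)\|_{L^2}+\|f\|_{L^{p_2'}\dot H^{\rho_2,q_2'}}+\|F\|_{L^2L^2}.
\]
If $f=F=0$, then also $\|w\|_{H^1(\R^+\times\{r\le4R\})}\lesssim\|\nabla w(0)\|_{L^2}$.
\end{theorem}

The new ingredient is the following estimate, in which $I_n=[n,n+1]$.

\begin{proposition}\label{local}
Let $\BK u=0$, $\chi\in C_0^\infty(\{r>r_0\})$, and let $(\rho,p,q)$ be a sharp pair with $p<\infty$. Then
\begin{equation}\label{localest}
\sum_{n\ge0}\Big(\|\chi u\|^2_{L^p(I_n;H^{1-\rho,q})}+\|\chi\partial_\tv u\|^2_{L^p(I_n;H^{-\rho,q})}\Big)\lesssim E[u](0).
\end{equation}
If $\chi$ vanishes near $\{r\in J_0\}$, then also $\|\chi\nabla u\|^2_{L^2L^2}\lesssim E[u](0)$.
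\end{proposition}

Energy is lost through the exit surface, so the evolution is only a semigroup. The argument of Christ and Kiselev \cite{CK} still applies.

\begin{lemma}\label{ck}
Let $S(t)$ be a semigroup on $\mathcal H$, let $\mathcal O$ be a linear map, and let $1\le\alpha<\beta\le\infty$. Suppose that, uniformly in $T$,
\[
\|\mathcal OS(t)x\|_{L^\beta(\R^+;X_1)}\lesssim\|x\|_{\mathcal H},\qquad\Big\|\int_0^TS(T-s)f(s)\,ds\Big\|_{\mathcal H}\lesssim\|f\|_{L^\alpha X_2}.
\]
Then $\|\mathcal O\int_0^tS(t-s)f(s)\,ds\|_{L^\beta X_1}\lesssim\|f\|_{L^\alpha X_2}$.
\end{lemma}

\begin{proof}
Let $\|f\|_{L^\alpha X_2}=1$. Bisect $\R^+$ repeatedly, so that each interval of generation $j$ carries mass $2^{-j}$ for the measure $\|f(s)\|^\alpha ds$. Up to a set which does not contribute, $\{s<t\}$ is the union over $j\ge1$ of the $2^{j-1}$ products of sibling intervals. On each product, factor $S(t-s)$ through the common endpoint; this gives the bound $2^{-j/\alpha}$. The total is $\lesssim\sum_j2^{j/\beta-j/\alpha}<\infty$.
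\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Since $p_2'<2<p_1$, Theorem~\ref{LE} and Lemma~\ref{ck} reduce the theorem to the two estimates
\begin{align}
\|\nabla(\chi_0u)\|^2_{L^p\dot H^{-\rho,q}}&\lesssim E[u](0)&&\text{if }\BK u=0,\label{H}\\
\sup_\tv E[u](\tv)&\lesssim\|f\|^2_{L^{p'}\dot H^{\rho,q'}}&&\text{if }\BK u=\chi_0f\text{ with zero data}.\label{D}
\end{align}
For $E[u](\Sigma_R^+)$ the lemma is applied with $\beta=2$. When $(p,q)=(\infty,2)$, both estimates follow from Theorem~\ref{LE} and Duhamel's formula. By Sobolev embeddings, the case $q<\infty$ thus reduces to sharp pairs with $p<\infty$. We consider such pairs in Steps 1--4.

\medskip\noindent{\bf Step 1: the homogeneous estimate.}
Let $\chi_R(r)$ equal $1$ for $r\le2R$ and $0$ for $r\ge3R$. Proposition~\ref{local} bounds $\chi_R\chi_0u$. The function $(1-\chi_R)u$ solves $\Box_{\tilde g}w=-[\BK,\chi_R]u$, and the right side is bounded in $L^2L^2$ by Theorem~\ref{LE}. Now Theorem~\ref{far} gives \eqref{H}.

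\medskip\noindent{\bf Step 2: moving the source.}
To prove \eqref{D}, normalize its right side to $1$, and fix $r_\flat<r_2<r_3<\min J_0$. After subtracting from $u$ functions of bounded energy, we claim that we can assume
\begin{equation}\label{source}
\BK u=f_0+F,\qquad\|f_0\|_{L^{p'}H^{\rho,q'}}+\|F\|_{L^2L^2}\lesssim1 .
\end{equation}
Here $f_0$ is supported in a compact range of radii in $(r_2,\infty)$, and $F$ in a compact range of radii in $(r_+,\infty)\setminus J_0$.

For the part $f_\infty$ of the source supported in $r\ge4R$, solve $\Box_{\tilde g}w=f_\infty$ with zero data. By Theorem~\ref{far} and Lemma~\ref{ck}, $w$ has bounded energy and is bounded in $H^1(\R^+\times\{r\le4R\})$. Subtracting $(1-\chi_R)w$ leaves an error of type $F$.

Split the part supported in $r\le r_3$ into pieces supported in short time intervals of fixed length. Solve forward for each piece, and cut the solution off after another short time. By the local Strichartz estimates and $\ell^{p'}\subset\ell^2$, the sum of these solutions has bounded energy, and the error $F_1$ is bounded in $L^2L^2$. By finite speed of propagation, $F_1$ is supported in $r\le r_4$ for some $r_4<\min J_0$.

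To move $F_1$ away from the horizon, solve $\BK w=F_1$ in $r_0\le r\le r_1$ with zero data and with $w=0$ on the time-like boundary $r=r_1$. In the energy identity for $Y$, this boundary contributes a positive multiple of $(Yr)|\partial_rw|^2\le0$ to the time derivative of the energy. By \eqref{red} and the Poincar\'e inequality, $w$ has bounded energy and is bounded in the space-time $H^1$ norm. We subtract $\chi w$, where $\chi(r)$ equals $1$ for $r\le(r_++r_1)/2$ and vanishes near $r_1$. This gives \eqref{source}.

\medskip\noindent{\bf Step 3: the energy away from the horizon.}
Here we use the Boyer-Lindquist slices $t=T$, on each of which $u$ vanishes near $r=r_+$. Let $w$ solve $\BK w=0$ for $t\le T$, with data at $t=T$ supported in $r\ge(r_++r_1)/2$ and of energy $e^2$. The isometry $(t,\phi)\mapsto(T-t,-\phi)$ turns $w$ into a forward solution. By local energy estimates, its energy on the slices $\tv=const$ is $\lesssim e^2$. Theorem~\ref{LE} and Proposition~\ref{local} therefore bound $w$ and $\nabla w$ in the norms dual to \eqref{source}. Thus
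\begin{equation}\label{pairing}
\Big|\int_{t\le T}\BK u\cdot Zw\,dV_g\Big|\lesssim e\qquad\text{for }Z\in\{1,\partial_t,\partial_\phi\}.
\end{equation}

Take $Z=1$ and data $(0,\chi u(T))$, with $\chi\geq 0$ a compactly supported cutoff. Green's formula and \eqref{pairing} show that $u(T)$ is bounded in $L^2$ on compact subsets of $\{r>(r_++r_1)/2\}$.

Next cover $[r_1,\infty)$ by finitely many cutoffs $\chi_j(r)$, supported in $r>(r_++r_1)/2$, such that a Killing field $Z_j=\partial_t+\omega_j\partial_\phi$ is uniformly time-like on the support of $\chi_j$. This is possible because $\partial_t+a(r'^2+a^2)^{-1}\partial_\phi$ is time-like near $r=r'>r_+$, and $\partial_t$ is time-like for large $r$. Take for $w$ the data $\chi_j^2(u,\partial_tu)(T)$, and put $e_j=\|\chi_j\nabla u(T)\|_{L^2}$, so that $e\lesssim e_j+1$. The polarized current $\mathbb T[u,w]Z_j$ has divergence $\frac12\BK u\cdot Z_jw$. Its flux through $t=T$ is at least $ce_j^2-Ce_j$. Hence $e_j\lesssim1$ by \eqref{pairing}, and
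\begin{equation}\label{ext}
\sup_T\int_{t=T,\ r\ge r_1}|\nabla u|^2dx\lesssim1 .
\end{equation}

\medskip\noindent{\bf Step 4: the energy near the horizon.}
Apply \eqref{red2} with $\chi=1$ for $r\le r_\flat$ and $r'=r_2$. By \eqref{source} and \eqref{ext}, the integral of its right side over any unit interval is $O(1)$. Hence $E_\chi\lesssim1$. Since $\tv=t$ for $r\ge r_\flat$, this and \eqref{ext} prove \eqref{D}.

\medskip\noindent{\bf Step 5: the case $q=\infty$.}
Let $2<p<\infty$ and $\rho=3/2-1/p$. Choose Strichartz pairs $(\rho_\pm,p_\pm,q)$ with $q<\infty$ and $p_-<p<p_+<\infty$. For any $w$, put $m_\pm(t)=\|w(t)\|_{\dot H^{-\rho_\pm,q}}$. Bernstein's inequality gives
\[
\||D_x|^{-\rho}w(t)\|_{L^\infty}\lesssim\sum_{k\in\mathbb Z}\min_\pm2^{k(1/p-1/p_\pm)}m_\pm(t)\lesssim m_-^{1-\vartheta}m_+^\vartheta,\qquad\frac1p=\frac{1-\vartheta}{p_-}+\frac\vartheta{p_+}.
\]
Taking $w=\nabla(\chi_0u)$ and using H\"older's inequality, we obtain \eqref{H}. For \eqref{D}, let $y$ be a unit functional on the energy space, and let $w$ be the distribution representing $f\mapsto y(u(T),\partial_\tv u(T))$. By \eqref{D} for $q<\infty$, it is bounded in $L^{p_\pm}\dot H^{-\rho_\pm,q}$, hence also in $L^p\dot H^{-\rho,\infty}$. This is \eqref{D} for $q=\infty$.
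\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}]
By \eqref{H} for the pair $(1,5,10)$, the boundedness of the Riesz transforms and Duhamel's formula,
\[
\|u\|_{L^5L^{10}}\lesssim E[u](0)^{1/2}+\|\BK u\|_{L^1L^2}.
\]
Since $\|u^5\|_{L^1L^2}=\|u\|^5_{L^5L^{10}}$, the contraction principle in $L^5L^{10}$ gives existence and Lipschitz dependence. Uniqueness follows from the same estimate on short time intervals, and the remaining bounds follow from Theorem~\ref{thm1}.
\end{proof}

\section{The estimate near the trapped set}

In this section we prove Proposition~\ref{local}. We write $t$ for $\tv$, assume that $u$ is real with $E[u](0)=1$, and enlarge $\chi$ so that it equals $1$ near $\{r\in J\}$. Unlabeled norms are $L^2$ norms or $L^2$ operator norms. For the semiclassical calculus see \cite{Zw}.

\medskip\noindent{\bf The half wave equation.}
Embed a neighborhood of the support of $\chi$ in a compact three dimensional manifold $X$. Extend $r$ to a smooth function on $X$, and the metric to a stationary Lorentzian metric on $\R\times X$ with space-like slices. The phrase ``over $J$'' refers to the original region $\{r\in J\}$. We have
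\[
P:=-(g^{tt})^{-1}\Box_g=(i\partial_t)^2-2b\,i\partial_t-L,
\]
where $b$ and $L$ are differential operators on $X$ of orders one and two. They are symmetric for the density $-g^{tt}\sqrt{|g|}$, and $ib$ and $L$ are real. Using the same letters for principal symbols, $b^2+L$ is a positive definite quadratic form. Put
\[
\sigma=b+\sqrt{b^2+L},\qquad\kappa^t=\exp(tH_\sigma).
\]
The trajectories of $\kappa^t$ are the null geodesics, parametrized by $t$.

Since $\sigma-b$ is elliptic, the symbol calculus gives $Z\in\Psi^1$ with principal symbol $\sigma$ and $Z^2-2bZ\equiv L$, where $\equiv$ means equality modulo smoothing operators on $X$. Then $P\equiv(i\partial_t-2b+Z)(i\partial_t-Z)$. Taking adjoints,
\[
P\equiv(i\partial_t-Z^*)(i\partial_t-2b+Z^*).
\]
Choose a positive invertible operator $Q\equiv Z+Z^*-2b$. Since $QZ\equiv L+Z^*Z$ is symmetric, we have $QZ\equiv Z^*Q$. Hence there is a self-adjoint $A\equiv Q^{-1/2}Z^*Q^{1/2}$, with principal symbol $\sigma$. We write $U(t)=e^{-itA}$ and $U=U(1)$.

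Let $v=\chi u$ and $v_+=Q^{-1/2}(i\partial_t-2b+Z^*)v$. Then
\[
(i\partial_t-A)v_+=G:=Q^{-1/2}Pv+\Psi^{-\infty}v+\Psi^{-\infty}v_+ .
\]
By Theorem~\ref{LE}, $v$ and $Pv$ are bounded in $L^2L^2$, and $Pv$ is supported away from $J$. The equation, applied on each $I_n$, then bounds $\partial_tv$ in $L^2H^{-2}$. Consequently, for any cutoff $\chi_1$ supported away from $J$,
\begin{equation}\label{vplus}
\|v_+\|_{L^\infty H^{1/2}}+\|v_+\|_{L^2H^{-3}}+\|\chi_1v_+\|_{L^2H^{1/2}}+\|G\|_{L^2H^{1/2}}\lesssim1 ,
\end{equation}
and over $J$ the function $G$ is bounded in $L^2H^N$ for every $N$.

We have $2\operatorname{Re}(Q^{1/2}v_+)=(Z^*+\overline{Z^*})v$, and the operator on the right is elliptic. The imaginary part of $Q^{1/2}v_+$ then recovers $\partial_tv$. By Duhamel's formula and the local Strichartz estimates, \eqref{localest} thus follows from
\begin{equation}\label{goal}
\sum_n\|U(t)v_+(n)\|^2_{L^p([0,1];H^{1/2-\rho,q})}\lesssim1 .
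\end{equation}

Let $K\subset T^*X\setminus0$ be the trapped set, consisting of the trajectories which stay over $J$ for all time. If $B\in\Psi^0$ and $\WF(B)\cap K=\emptyset$, then
\begin{equation}\label{offK}
\sum_n\sup_{t\in I_n}\|Bv_+(t)\|^2_{H^{1/2}}\lesssim1 .
\end{equation}
Indeed, by a partition of unity we may assume that $\kappa^s(\WF(B))$ lies over $\{\chi_1=1\}$ for all $s$ in some interval. Express $v_+(t)$ in terms of $v_+(t+s)$ by Duhamel's formula, use Egorov's theorem, average in $s$, and apply \eqref{vplus}. For the finitely many $n$ where $t+s$ may be negative, use the first bound in \eqref{vplus}. The last assertion of Proposition~\ref{local} is a consequence of \eqref{offK}.

\medskip\noindent{\bf The trapped set.}
Let $(\tau,\xi,\Phi,\Theta)$ be dual to $(t,r,\phi,\theta)$. Near $r\in J_0$, the symbol $\varrho^2g^{-1}$ equals
\[
\mathcal G=\Delta\xi^2-V+\Theta^2+\Big(a\tau\sin\theta+\frac\Phi{\sin\theta}\Big)^2,\qquad V=\frac{((r^2+a^2)\tau+a\Phi)^2}\Delta .
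\]
On the sheet $\tau=-\sigma$, $H_{\mathcal G}$ is a positive multiple of $\partial_t+H_\sigma$. We use the following facts, proved for all $|a|<M$ in \cite[\S3.2]{Dy1}. The set $K$ is given by $\xi=\partial_rV=0$. On $K$ we have $\partial_r^2V>0$ and $\sigma>0$. Finally, on $K\cap\{\sigma=1\}$,
\begin{equation}\label{subexp}
\|d\kappa^t|_{TK}\|\lesssim_\epsilon e^{\epsilon|t|}\qquad\text{for all }\epsilon>0 .
\end{equation}

Let $r_a(\tau,\Phi)$ be the critical point of $V$. Write $V(r)-V(r_a)=\zeta^2$, with $\zeta(r,\tau,\Phi)$ smooth and $\partial_r\zeta>0$. Then
\[
H_{\mathcal G}(\zeta\pm\sqrt\Delta\,\xi)=\pm2\sqrt\Delta\,\partial_r\zeta\cdot(\zeta\pm\sqrt\Delta\,\xi).
\]
Set $\varphi_\pm=(\zeta\pm\sqrt\Delta\,\xi)/\sigma$, with $\tau=-\sigma$. These functions are homogeneous of degree zero and define $K$. With the convention $\{f,g\}=H_fg$, they satisfy
\begin{equation}\label{phi}
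\begin{gathered}
H_\sigma\varphi_\pm=\pm\lambda\varphi_\pm,\quad\lambda\ge\lambda_0>0\quad\text{near }K,\\
\pm\{\varphi_\pm,r\}>0,\quad\{\varphi_+,\varphi_-\}>0\quad\text{on }K .
\end{gathered}
\end{equation}
The substitution $\tau=-\sigma$ does not affect these brackets on $K$, because $H_\sigma r$ and $H_\sigma\varphi_\pm$ vanish there.

Let $\U=\{|\varphi_+|<\delta,\ |\varphi_-|<\delta\}$, with $\delta$ small. Fix a self-adjoint semiclassical operator $\Pi$ with $0\le\Pi\le1$, which is microsupported in $\U\cap\{\frac14<\sigma<4\}$ and equals the identity microlocally near $K\cap\{\frac12\le\sigma\le2\}$. Define
\[
W=\Pi U,\qquad(Tw)(t)=T(t)w=U(t)\Pi w,\quad t\in[0,1].
\]
The local Strichartz estimates say that $\|T\|_{L^2\to L^pL^q}\lesssim h^{-\rho}$ for all sharp pairs. The key point is that different unit time intervals interact weakly.

\begin{proposition}\label{decay}
For a suitable arbitrarily small $\delta$, all small $h$, and each sharp pair with $p<\infty$, there is $c>0$, independent of $h$, such that
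\[
\sum_{n\ge0}\|W^n\|\lesssim|\ln h|,\qquad\|TW^nT^*\|_{L^{p'}L^{q'}\to L^pL^q}\lesssim h^{-2\rho}e^{-cn}.
\]
\end{proposition}

\begin{proof}[Proof of \eqref{goal}]
Let $A'\in\Psi^1$ be positive, elliptic, and equal to $A$ microlocally in a conic neighborhood of $K$. We take $\delta$ so small that $\kappa^t\U$, for $|t|\le1$, lies in this neighborhood and over $J$. Decompose $v_+(n)$ into the Littlewood-Paley pieces $w_n=\beta(hA')v_+(n)$, where $h$ is dyadic and $\beta$ is supported in $[\frac12,2]$. Bounded frequencies are controlled by \eqref{vplus}. As $p,q\ge2$, the Littlewood-Paley inequality reduces \eqref{goal} to
\begin{equation}\label{goal2}
\sum_hh^{2\rho-1}\sum_n\|U(t)w_n\|^2_{L^pL^q}\lesssim1 .
\end{equation}

Fix $h$, $N$, and functions $f_0,\dots,f_{N-1}$ with $\sum\|f_n\|^2_{L^{p'}L^{q'}}=h^{2\rho}$. Define $z_N=0$ and $z_n=W^*z_{n+1}+T^*f_n$. We have $\|z\|^2-\|W^*z\|^2\ge\la(1-\Pi)z,z\ra$. Expanding $\|z_n\|^2$, summing in $n$ and using Proposition~\ref{decay}, we get
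\[
\|z_0\|^2+\sum_{n\ge1}\la(1-\Pi)z_n,z_n\ra\le2\sum_{n\le l}|\la TW^{*(l-n)}T^*f_l,f_n\ra|\lesssim1 .
\]
The proposition also gives $\sum\|z_n\|^2\lesssim|\ln h|^2$. Summation by parts yields
\[
\sum_n\la Tw_n,f_n\ra=\la w_0,z_0\ra+\sum_n\la(1-\Pi)w_{n+1}+\Pi(w_{n+1}-Uw_n),z_{n+1}\ra .
\]
By Cauchy-Schwarz and duality,
\[
h^{2\rho}\sum_n\|Tw_n\|^2_{L^pL^q}\lesssim\|w_0\|^2+\sum_n\la(1-\Pi)w_n,w_n\ra+|\ln h|^2\sum_n\|\Pi(w_{n+1}-Uw_n)\|^2 .
\]
By the local Strichartz estimates, the same bound holds for $U(t)w_n-Tw_n=U(t)(1-\Pi)w_n$, up to $O(h^\infty)$ errors.

Now multiply by $h^{-1}$ and sum in $h$. The first term on the right is controlled by \eqref{vplus}. The second is controlled by \eqref{offK}, since $(1-\Pi)\beta(hA')(1-B)=O(h^\infty)$ for a suitable $B$ microsupported away from $K$. The third is $O(h^\infty)$, because $\Pi[\beta(hA'),U]=O(h^\infty)$ and $G$ is smooth over $J$. This proves \eqref{goal2}.
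\end{proof}

It remains to prove Proposition~\ref{decay}. We need three lemmas. The first is a refinement of the local $L^4$ estimate, and does not involve trapping.

\begin{lemma}\label{refined}
Let $\|w\|\le1$ and $h\le\varepsilon\le1$. Suppose that $\|T(t)w\|_{L^2(B)}\le\varepsilon$ for all $t\in[0,1]$ and all balls $B$ of radius $h^{1/2}$. Then
\[
\|Tw\|_{L^4L^4}\lesssim h^{-1/2}\varepsilon^{1/64}.
\]
\end{lemma}

\begin{proof}
We split $[0,1]$ into short intervals and use a microlocal partition of unity. By Egorov's theorem, each piece is a semiclassical operator applied to $T(t)w$, so it satisfies the hypothesis up to a constant. Modulo $O(h^\infty)$, we may thus replace $Tw$ by
\[
\mathfrak u(z)=\mathcal Tg(z)=h^{-3/2}\int e^{iS(z,\xi)/h}\mathfrak a(z,\xi)g(\xi)\,d\xi,\qquad z=(t,x),\quad\|g\|\le1 .
\]
Here $t$ is small, $x$ lies in a small coordinate ball, and $S=x\cdot\xi-t\sigma(x,\xi)+O(t^2)$ is homogeneous of degree one in $\xi$. After a rotation, the amplitude is supported where $\xi=\xi_1(1,\eta)$, with $\xi_1\approx1$ and $\eta$ in a compact subset of a small open disk $D$.

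\medskip\noindent{\bf Step 1: the kernel.}
The kernel $\mathcal K(z,z')$ of $\mathcal T\mathcal T^*$ has phase $\psi=S(z,\xi)-S(z',\xi)=\xi_1\psi_{z,z'}(\eta)$. Define
\[
m(z,z')=\min_{\eta\in\bar D}|\partial_\xi\psi(1,\eta)|\approx\min_{\eta\in\bar D}\big(|\psi_{z,z'}|+|\partial_\eta\psi_{z,z'}|\big).
\]
For a large constant $C_0$, if $|x-x'|\ge C_0|t-t'|$ then $|\partial_\xi\psi|\approx|x-x'|$. Otherwise $m\lesssim|t-t'|$. In that case, since $\partial_\eta^2\sigma(x,1,\eta)>0$ and the times are small, $\psi_{z,z'}/(t-t')$ belongs to a bounded family of uniformly concave functions on $D$. We claim that
\begin{equation}\label{kernel}
|\mathcal K(z,z')|\lesssim h^{-2}|t-t'|^{-1}(1+m(z,z')/h)^{-1}.
\end{equation}
In the first case this follows by integrating by parts twice. In the second we may assume $|t-t'|\ge h$. If $\psi_{z,z'}$ has no critical point in $D$, its gradient is $\gtrsim|t-t'|$ on the support of the amplitude, and we again integrate by parts twice. If it has a critical point $\eta_c$, stationary phase in $\eta$ gains $h/|t-t'|$. Integration by parts in $\xi_1$ then gains $(1+|\psi_{z,z'}(\eta_c)|/h)^{-1}$, and $m\le|\psi_{z,z'}(\eta_c)|$. This proves \eqref{kernel}.

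Let $\mathcal K_\ell$ be the part of $\mathcal K$ with $\ell/2<|t-t'|\le\ell$. Using \eqref{kernel}, the $L^2$ bound for $\mathcal T(t)$, and the $L^4$ Strichartz estimate together with Young's inequality in time, we obtain
\begin{equation}\label{Kl}
\|\mathcal K_\ell\|_{L^1\to L^\infty}\lesssim h^{-2}\ell^{-1},\qquad\|\mathcal K_\ell\|_{L^2\to L^2}\lesssim\ell,\qquad\|\mathcal K_\ell\|_{L^{4/3}\to L^2}\lesssim h^{-1/2}\ell^{1/2}.
\end{equation}
We now argue as in \cite{BS}. Summing the minimum of the first and third bounds over dyadic $\ell$ shows that $\mathcal K$ is of restricted weak type $(6/5,3)$, with norm $O(h^{-1})$. By symmetry it is also of restricted weak type $(3/2,6)$. Real interpolation gives $\mathcal K:L^{4/3,2}\to L^{4,2}$, and so $\|\mathfrak u\|_{L^{4,2}}\lesssim h^{-1/2}$. Since $\|\mathfrak u\|_{L^4}^2\lesssim\|\mathfrak u\|_{L^{4,2}}\|\mathfrak u\|_{L^{4,\infty}}$, it suffices to prove that
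\begin{equation}\label{weak}
\gamma:=\min(1,h^2\alpha^4|E|)\lesssim\varepsilon^{1/8},\qquad\text{where }E=\{|\mathfrak u|>\alpha\},\ \alpha>0 .
\end{equation}

\medskip\noindent{\bf Step 2: large subsets of $E$ meet a light cone.}
Put $\ell=(h\alpha)^{-2}$, so that $|E|\ge\gamma h^2\ell^2$. For $0<\gamma'\le1$ and a large constant $C_1$, let
\[
\mathcal C_{\gamma'}(z_0)=\{z:\ \gamma'\ell/C_1\le|t-t_0|\le C_1\ell,\ \ m(z,z_0)\le C_1^2h/\gamma'\}.
\]
We claim that if $F\subset E$ and $|F|\ge\gamma'h^2\ell^2$, then
\begin{equation}\label{cone}
|F\cap\mathcal C_{\gamma'}(z_0)|\gtrsim\gamma'|F|\qquad\text{for some }z_0\in F .
\end{equation}
Indeed, with $f=1_F\,\mathfrak u/|\mathfrak u|$ we have $\alpha^2|F|^2\le\|\mathcal T^*f\|^2=\la\mathcal Kf,f\ra$. By \eqref{Kl}, the pairs with $|t-t'|\le\gamma'\ell/C_1$ contribute $\lesssim\gamma'\ell|F|/C_1\le\alpha^2|F|^2/C_1$. For all other pairs with $z\notin\mathcal C_{\gamma'}(z')$, \eqref{kernel} gives $|\mathcal K|\lesssim\alpha^2/C_1$. Both contributions can be absorbed if $C_1$ is large. On the remaining pairs $|\mathcal K|\lesssim\alpha^2/\gamma'$, and \eqref{cone} follows.

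Apply \eqref{cone} first to $E$ with $\gamma'=\gamma$, and then to $F_1=E\cap\mathcal C_\gamma(z_0)$ with $\gamma'=c\gamma^2$. We obtain a point $z_1\in F_1$ and a set $F_2\subset F_1$ with $|F_2|\gtrsim\gamma^4h^2\ell^2$. For each $z\in F_2$, any two of the points $z_0,z_1,z$ satisfy
\begin{equation}\label{triangle}
\gamma^2\ell\lesssim|t-t'|\lesssim\ell,\qquad m\le d:=Ch\gamma^{-2}.
\end{equation}

\medskip\noindent{\bf Step 3: $F_2$ lies in a tube.}
We show that each time slice of $F_2$ has diameter $\lesssim\gamma^{-4}h^{1/2}$. If $\gamma^2\ell\lesssim d$ this is clear, since $|x-x_0|\lesssim\ell+d\lesssim\gamma^{-4}h$. Otherwise \eqref{triangle} forces $|x-x'|\le C_0|t-t'|$ for all three pairs. Label the three points $1,2,3$ in order of increasing time. For $i>j$ let $\psi_{ij}$ be the corresponding phase, and let $\eta_{ij}$ attain the minimum in the definition of $m$. By concavity,
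\[
\psi_{ij}(\eta)\le Cd-c\gamma^2\ell|\eta-\eta_{ij}|^2,\qquad\eta\in\bar D .
\]
Evaluate the identity $\psi_{31}=\psi_{32}+\psi_{21}$ at $\eta_{31}$, where the left side is $O(d)$. It follows that the three points $\eta_{ij}$ are within $C\gamma^{-2}(h/\ell)^{1/2}$ of each other.

Let $\xi_*=(1,\eta_*)$ be the minimizer for the pair $z_0,z_1$, which does not depend on $z$. Since $|t-t_0|\lesssim\min(1,\ell)$, we conclude that
\[
|\partial_\xi S(z,\xi_*)-\partial_\xi S(z_0,\xi_*)|\lesssim d+|t-t_0|\gamma^{-2}(h/\ell)^{1/2}\lesssim\gamma^{-2}h^{1/2}.
\]
The map $x\mapsto\partial_\xi S(t,x,\xi_*)$ is bi-Lipschitz, so the claim follows.

Each slice of $F_2$ is therefore covered by $O(\gamma^{-12})$ balls of radius $h^{1/2}$, and $F_2$ lies in a time interval of length $O(\ell)$. Hence
\[
\gamma^4\ell\lesssim\alpha^2|F_2|\le\int_{F_2}|\mathfrak u|^2\lesssim\ell\gamma^{-12}\varepsilon^2,
\]
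which is \eqref{weak}.
\end{proof}

The second lemma follows the hypersurfaces $r=const$ under the flow. Its $C^k$ norms are taken on $\sigma=1$.

\begin{lemma}\label{graph}
Given $k$, there are $n_0$, an arbitrarily small $\delta$, and $c,C>0$ with the following property. For every $s\in[0,1]$ and every value $r'$ of $r$, there are smooth real functions $\theta_n$ on $\U$, $n\ge n_0$, homogeneous of degree zero, such that:

(a) $\|\theta_n-\varphi_-\|_{C^k}\le Ce^{-cn}$;

(b) $\theta_{n_0}=\mu_*\cdot(r\circ\kappa^{s-n_0}-r')$, with $\|\mu_*\|_{C^{k-1}}\le C$;

(c) $\theta_{n+1}=\mu_n\cdot\theta_n\circ\kappa^{-1}$ on $\U\cap\kappa^1\U$, with $|\mu_n|\le e^{-c}$ and $\|\mu_n\|_{C^{k-1}}\le C$.
\end{lemma}

\begin{proof}
We work on $\sigma=1$, in coordinates $y=\varphi_-$ and $Y=(\varphi_+,z)$ with $z\in K$. Write $H_\sigma=-\lambda y\partial_y+\mathcal V(y,Y)$, where $\mathcal V$ is a vector field in the $Y$ variables. At $K$, the tangent space to $\{y=0\}$ is the invariant sum $TK\oplus\R H_{\varphi_-}$, and the second summand contracts backward in time. By \eqref{subexp}, on this space
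\begin{equation}\label{back}
\|d\kappa^{-t}\|\lesssim_\epsilon e^{\epsilon t},\qquad t\ge0,\quad\epsilon>0 .
\end{equation}
Fix $\epsilon=\lambda_0/(8k)$. Averaging $e^{-2\epsilon t}|d\kappa^{-t}\cdot|^2$ over a long time interval gives a Riemannian metric in the $Y$ variables for which $\la\nabla_e\mathcal V(0,Y),e\ra\ge-2\epsilon|e|^2$ near $K$.

Let $\mathfrak b=r\circ\kappa^{s-n_0}$. On $K$, \eqref{phi} gives $|H_{\varphi_+}\mathfrak b|\gtrsim e^{\lambda_0n_0}$, while \eqref{back} gives $|\nabla_Y\mathfrak b|\lesssim e^{\epsilon n_0}$. Given a small $\epsilon_1$, we can therefore choose $n_0$, and then $\delta\le\epsilon_1$, so that $|\nabla_Y\mathfrak b|<\epsilon_1|\partial_y\mathfrak b|$ for $|y|\le3\delta$, $|\varphi_+|\le\delta$. In this region $\{\mathfrak b=r'\}$ is a graph $y=\tilde g(Y)$ over the set where a solution exists, and $|\nabla\tilde g|\le\epsilon_1$.

Compose $\tilde g$ with a smooth nondecreasing function which has derivative at most $1$, is the identity on $[-\frac32\delta,\frac32\delta]$, and equals $\pm2\delta$ for $\pm y\ge\frac52\delta$. Extending by the constants $\pm2\delta$, we obtain a smooth function $g_0$ on $\{|\varphi_+|\le\delta\}$ with $\|g_0\|_{C^1}\lesssim\epsilon_1$. All its derivatives are bounded uniformly in $s,r'$, and $y-g_0$ satisfies (b).

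The image of the graph of $g_0$ under the flow is described by the equation
\[
\partial_tg+\mathcal V(g,Y)g=-\lambda(g,Y)g,\qquad g(n_0)=g_0 .
\]
No boundary condition is needed, as the characteristics leave through $|\varphi_+|=\delta$. Clearly $|g|\le2\delta e^{-\lambda_0(t-n_0)}$. Differentiating $j\le k$ times gives, along characteristics,
\[
\frac d{dt}|\nabla^jg|\le\big(-\lambda_0+2j\epsilon+C_j\|g\|_{C^1}\big)|\nabla^jg|+C(\|g\|_{C^{j-1}})\,\|g\|_{C^{j-1}} .
\]
Here $C_j$, and both constants when $j=1$, do not depend on $\epsilon_1$ or $\delta$. For small $\epsilon_1$, the case $j=1$ shows that $\|g\|_{C^1}$ remains $O(\epsilon_1)$, so the solution is global. By induction on $j$, $\|g\|_{C^k}$ decays exponentially. Thus $\theta_n=y-g(n,Y)$ satisfies (a).

By \eqref{phi}, a unit time trajectory with both endpoints in $\U$ stays in $\U$. Along it,
\[
\frac d{dt}(y-g)=-\big(\lambda+O(\epsilon_1)\big)(y-g),
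\]
with a coefficient which is bounded in $C^{k-1}$. This gives (c).
\end{proof}

The last lemma is a form of the uncertainty principle. From now on $\Op$ is a semiclassical quantization which is self-adjoint on real symbols. We fix $k$ so large that all remainders below are controlled by the $C^{k-1}$ norms of the symbols.

\begin{lemma}\label{unc}
Let $\theta,\beta$ be real symbols, supported in a fixed compact set and bounded in $C^k$. Suppose that $\{\theta,\beta\}\ge c$, or $\{\theta,\beta\}\le-c$, in a fixed neighborhood of $\WF_h(\Pi)$. If $v=\Pi v'$ with $\|v'\|\le1$, then for every $w$
\[
|\la v,w\ra|\lesssim\big(h^{-1/2}\|\Op(\theta)v\|+h^{1/2}\big)^{1/2}\big(\|w\|+h^{-1/2}\|\Op(\beta)w\|\big).
\]
\end{lemma}

\begin{proof}
Let $\Theta=\Op(\theta)$, $B=h^{-1/2}\Op(\beta)$ and $\mathcal R=(B-i)^{-1}$. Then $i[\Theta,B]=h^{1/2}\Op(\{\theta,\beta\})+O(h^{3/2})$ and $[[\Theta,B],B]=O(h)$. From the formula $\arctan B=\int_0^\infty s^{-1}e^{-s}\sin(sB)\,ds$ we obtain
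\[
i[\Theta,\arctan B]=\mathcal R^*\mathcal R\,i[\Theta,B]+O(h)=h^{1/2}\mathcal R^*\Op(\{\theta,\beta\})\mathcal R+O(h).
\]
Let $\tilde\Pi$ be a cutoff which is microsupported in the given neighborhood and equals the identity near $\WF_h(\Pi)$. Since $[\tilde\Pi,\mathcal R]=O(h^{1/2})$, we have $\|(1-\tilde\Pi)\mathcal Rv\|\lesssim h^{1/2}$. Taking the expectation of the commutator in $v$ and using G\aa rding's inequality, we find $h^{1/2}\|\mathcal Rv\|^2\lesssim\|\Theta v\|+h$. Finally, $|\la v,w\ra|\le\|\mathcal Rv\|\,\|(B+i)w\|$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{decay}]
Let $0\le\psi\le1$ be compactly supported in $\U$ and equal to $1$ near $\WF_h(\Pi)$. We first show that
\begin{equation}\label{balls}
\|1_BT(t)W^nT(s)^*1_{B'}\|\lesssim e^{-cn}+h^{1/4}
\end{equation}
for all $s,t\in[0,1]$ and all balls $B,B'$ of radius $h^{1/2}$. We may assume that $n$ is large. Let $r'',r'$ be the values of $r$ at the centers of $B,B'$, and take the functions $\theta_n$ given by Lemma~\ref{graph}. For unit vectors $v',w'$ put
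\[
v_n=W^nT(s)^*1_{B'}v',\qquad w=T(t)^*1_Bw',\qquad\Theta_n=\Op(\psi\theta_n).
\]
Since $|r-r'|\lesssim h^{1/2}$ on $B'$, Egorov's theorem and (b) give $\|\Theta_{n_0}v_{n_0}\|\lesssim h^{1/2}$. By (c) and Egorov's theorem for a single time step,
\[
\Theta_{n+1}W\Pi=\Op(\tilde\mu_n)U\Theta_n\Pi+O(h).
\]
Here $\tilde\mu_n$ is the product of $\mu_n$, $\psi\circ\kappa^{-1}$ and the symbol of $\Pi$, so $\|\Op(\tilde\mu_n)\|\le e^{-c/2}$ for small $h$. Each $v_n$ is $\Pi$ applied to a vector of norm at most one. Therefore
\begin{equation}\label{rec}
\|\Theta_{n+1}v_{n+1}\|\le e^{-c/2}\|\Theta_nv_n\|+Ch ,
\end{equation}
and $\|\Theta_nv_n\|\lesssim e^{-cn/2}h^{1/2}+h$.

On the other hand, $\|\Op(\beta)w\|\lesssim h^{1/2}$ for $\beta=\psi\cdot(r\circ\kappa^t-r'')$. By \eqref{phi}, $\{\varphi_-,r\circ\kappa^t\}<0$ on $K$. For small $\delta$ and large $n$, (a) then shows that $\{\psi\theta_n,\beta\}\le-c$ near $\WF_h(\Pi)$. Lemma~\ref{unc}, applied to $v_n$ and $w$, yields \eqref{balls}.

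By \eqref{phi}, the argument for \eqref{rec} also applies to the constant sequence $\theta_n=\varphi_-$, and in the reverse time direction to $\varphi_+$. Hence
\[
\|\Op(\psi\varphi_-)W^n\|+\|\Op(\psi\varphi_+)W^{*n}\|\lesssim e^{-cn}+h .
\]
For $n=\lceil C|\ln h|\rceil$ the right side is $O(h)$. Applying Lemma~\ref{unc} to $W^nv'$ and $W^{*n}w'$, we get $\|W^{2n}\|\lesssim h^{1/4}$. Since $\|W\|\le1$, this implies
\begin{equation}\label{long}
\|W^n\|\le e^{-cn}\qquad\text{for }n\ge C'|\ln h| ,
\end{equation}
and the first assertion follows.

Denote the right side of \eqref{balls} by $\varepsilon_n$. The adjoint of \eqref{balls} and Lemma~\ref{refined} give
\[
\|TW^{*n}T(t)^*1_B\|_{L^2\to L^4L^4}\lesssim h^{-1/2}\varepsilon_n^{1/64}.
\]
By duality, if $\|f\|_{L^{4/3}L^{4/3}}\le ch^{1/2}$ then $w=W^nT^*f$ satisfies the hypothesis of Lemma~\ref{refined} with $\varepsilon\lesssim\varepsilon_n^{1/64}$. A second application of that lemma gives
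\[
\|TW^nT^*\|_{L^{4/3}L^{4/3}\to L^4L^4}\lesssim h^{-1}\varepsilon_n^{1/4096}.
\]
For $n\le C'|\ln h|$ we have $\varepsilon_n\lesssim e^{-c'n}$, and for larger $n$ we use \eqref{long} instead. This proves the second assertion for $p=q=4$. For all sharp pairs, the local Strichartz estimates give the bound $O(h^{-2\rho})$. Interpolating, we obtain exponential decay for every $2<p<\infty$.
\end{proof}

This completes the proof of Proposition~\ref{local}, and hence of Theorems~\ref{thm1} and \ref{thm3}.

\section{The extremal case}

In this section we prove Theorem~\ref{thm2}. By scaling and reflection we may take $a=M=1$. If the estimate held, then by Duhamel's formula and time translation invariance we would have
\begin{equation}\label{false}
\|\nabla u\|_{L^p([t_0,\infty);\dot H^{-\rho,q})}\lesssim E[u](t_0)^{1/2}+\|\BK u\|_{L^1([t_0,\infty);L^2)}
\end{equation}
for all smooth $u$ with bounded support on each slice. We construct $u$ for which the right side is finite and the left side is not.

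Write $v=v_+$ and $x=r-1$. In the coordinates $(v,x,\phi_+,\theta)$,
\[
\varrho^2\BK=\partial_xx^2\partial_x+2(r^2+1)\partial_v\partial_x+2r\partial_v+2\partial_x\partial_{\phi_+}+2\partial_v\partial_{\phi_+}+\sin^2\theta\,\partial_v^2+\Delta_{\mathbb S^2}.
\]
Let $Y=e^{2i\phi_+}S(\theta)$ be the lowest eigenfunction of $-\Delta_{\mathbb S^2}+\sin^2\theta$ of this form. Its eigenvalue satisfies $6\le\Lambda\le7$. For a function $w(v,x)$ we have $\varrho^2\BK(e^{-iv}Yw)=e^{-iv}Y\mathcal Lw$, where
\begin{align*}
\mathcal L&=\mathcal L_0-2i(x^2\partial_x+x)+\mathcal R\partial_v,\\
\mathcal L_0&=4\partial_v\partial_x+\partial_xx^2\partial_x-4ix\partial_x+4-2i-\Lambda,\\
\mathcal R&=(4x+2x^2)\partial_x+2+2x+4i+\sin^2\theta\,(\partial_v-2i).
\end{align*}
Let $\gamma$ solve $\gamma(\gamma-1)=\Lambda-8$. Since $\Lambda-8<-\frac14$, we have $\operatorname{Re}\gamma=\frac12$ and $\operatorname{Im}\gamma\ne0$. Put $s=\gamma-2i$ and
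\[
w=v^{-s-4i}(4+xv)^{-s},\qquad|w|\approx v^{-1}(x+v^{-1})^{-1/2}.
\]
A direct computation, using $s(s-1+4i)=\Lambda-4+2i$, shows that $\mathcal L_0w=0$.

For functions of $x$ alone, $\mathcal L\Psi=0$ is an ordinary differential equation with a regular singular point at $x=0$. One exponent there is $-s$, and the other differs from it by a nonzero imaginary number. So there is a solution $\Psi=x^{-s}G(x)$ with $G$ smooth on $[0,\infty)$ and $G(0)=1$. The function $y=x^{1-2i}e^{-ix}\Psi$ solves
\[
y''+\big((1+2/x)^2+(4-\Lambda)x^{-2}\big)y=0 .
\]
The coefficient tends to $1$ and has an integrable derivative, so $y$ and $y'$ are bounded at infinity. Hence $|G|+|G'|\lesssim(1+x)^{-1/2}$.

Using $\mathcal L_0w=0$, $\mathcal L\Psi=0$ and $x\partial_xw=-sw+4sw/(4+xv)$, we find
\[
\mathcal L(Gw)=4G'\partial_vw+\frac{8sx}{4+xv}(G'-iG)w+\mathcal R(G\partial_vw)=O\big(v^{-1}(1+x)^{3/2}|w|\big).
\]
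Now let
\[
u=e^{-iv}\,Y\,G(x)\,w(v,x)\,\chi(x/v),\qquad\tv\ge t_0,
\]
where $\chi=1$ on $[0,\frac18]$, $\chi=0$ on $[\frac14,\infty)$, and $t_0$ is large. On the support of $u$ we have $v\approx\tv$. The terms in which $\chi$ is differentiated obey the same bound as $\mathcal L(Gw)$. Therefore
\[
|\BK u|\lesssim\tv^{-2}(1+x)^{-1/2}(x+\tv^{-1})^{-1/2}\,1_{\{x\lesssim\tv\}},\qquad\|\BK u(\tv)\|_{L^2}\lesssim\tv^{-3/2},
\]
and the right side of \eqref{false} is finite.

In the shell $1\le x\tv\le2$ we have $|\partial_ru|\approx\tv^{1/2}|Y|$, and each further spatial derivative costs at most a factor of $\tv$. Take a nonzero cutoff $0\le\psi\in C_0^\infty(1,2)$, and test $\partial_ru$ against $\varphi=\tv^{-1/2}\psi(x\tv)\overline{\partial_ru}$. Since $0<\rho<1$,
\[
\int\varphi\,\partial_ru\approx\tv^{-1/2},\qquad\|\varphi\|_{\dot H^{\rho,q'}}\lesssim\tv^{\rho-1/q'} .
\]
The same bound holds for $\varphi$ times the components of the unit radial vector. As $\varphi$ is supported in $r>1$, every extension of $\nabla u$ satisfies
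\[
\|\nabla u(\tv)\|_{\dot H^{-\rho,q}}\gtrsim\tv^{1/2-1/q-\rho}=\tv^{-1/p},
\]
where we used that the pair is sharp. The left side of \eqref{false} is thus infinite, and Theorem~\ref{thm2} is proved. \qed

\begin{thebibliography}{99}

\bibitem{BS} J.-G. Bak and A. Seeger, Extensions of the Stein-Tomas theorem, Math. Res. Lett. 18 (2011).

\bibitem{Bo} J. Bourgain, Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations I, Geom. Funct. Anal. 3 (1993).

\bibitem{BGH} N. Burq, C. Guillarmou and A. Hassell, Strichartz estimates without loss on manifolds with hyperbolic trapped geodesics, Geom. Funct. Anal. 20 (2010).

\bibitem{CGZ} M. Casals, S. Gralla and P. Zimmerman, Horizon instability of extremal Kerr black holes: nonaxisymmetric modes and enhanced growth rate, Phys. Rev. D 94 (2016).

\bibitem{CK} M. Christ and A. Kiselev, Maximal functions associated to filtrations, J. Funct. Anal. 179 (2001).

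\bibitem{DR} M. Dafermos and I. Rodnianski, Lectures on black holes and linear waves, Clay Math. Proc. 17 (2013).

\bibitem{DRSR} M. Dafermos, I. Rodnianski and Y. Shlapentokh-Rothman, Decay for solutions of the wave equation on Kerr exterior spacetimes III: the full subextremal case $|a|<M$, Ann. of Math. 183 (2016).

\bibitem{Dy1} S. Dyatlov, Asymptotics of linear waves and resonances with applications to black holes, Comm. Math. Phys. 335 (2015).

\bibitem{Dy2} S. Dyatlov, Spectral gaps for normally hyperbolic trapping, Ann. Inst. Fourier 66 (2016).

\bibitem{Ga} D. Gajic, Azimuthal instabilities on extremal Kerr, arXiv:2302.06636.

\bibitem{GV} J. Ginibre and G. Velo, Generalized Strichartz inequalities for the wave equation, J. Funct. Anal. 133 (1995).

\bibitem{GZ} S. Gralla and P. Zimmerman, Scaling and universality in extremal black hole perturbations, J. High Energy Phys. (2018).

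\bibitem{HPS} M. Hirsch, C. Pugh and M. Shub, Invariant manifolds, Lecture Notes in Math. 583, Springer, 1977.

\bibitem{HSTZ} X. Huang, C. D. Sogge, Z. Tao and Z. Zhang, Lossless Strichartz and spectral projection estimates on unbounded manifolds, preprint (2025).

\bibitem{KT} M. Keel and T. Tao, Endpoint Strichartz estimates, Amer. J. Math. 120 (1998).

\bibitem{MMTT} J. Marzuola, J. Metcalfe, D. Tataru and M. Tohaneanu, Strichartz estimates on Schwarzschild black hole backgrounds, Comm. Math. Phys. 293 (2010).

\bibitem{MT} J. Metcalfe and D. Tataru, Global parametrices and dispersive estimates for variable coefficient wave equations, Math. Ann. 353 (2012); arXiv:0707.1191.

\bibitem{MT2} J. Metcalfe and D. Tataru, Decay estimates for variable coefficient wave equations in exterior domains, in Advances in phase space analysis of partial differential equations, Birkh\"auser, 2009; arXiv:0806.3409.

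\bibitem{MSS} G. Mockenhaupt, A. Seeger and C. D. Sogge, Local smoothing of Fourier integral operators and Carleson-Sj\"olin estimates, J. Amer. Math. Soc. 6 (1993).

\bibitem{Ra} J. Ramos, A refinement of the Strichartz inequality for the wave equation with applications, Adv. Math. 230 (2012).

\bibitem{Str} R. S. Strichartz, Restrictions of Fourier transforms to quadratic surfaces and decay of solutions of wave equations, Duke Math. J. 44 (1977).

\bibitem{TT} D. Tataru and M. Tohaneanu, A local energy estimate on Kerr black hole backgrounds, Int. Math. Res. Not. (2011).

\bibitem{To} M. Tohaneanu, Strichartz estimates on Kerr black hole backgrounds, Trans. Amer. Math. Soc. 364 (2012).

\bibitem{WZ} J. Wunsch and M. Zworski, Resolvent estimates for normally hyperbolic trapped sets, Ann. Henri Poincar\'e 12 (2011).

\bibitem{Zw} M. Zworski, Semiclassical analysis, Grad. Stud. Math. 138, Amer. Math. Soc., 2012.

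\end{thebibliography}

\end{document}
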